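\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\re}{\operatorname{Re}}
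\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Exotic $\R^4$'s which embed in no compact $4$--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuum of smoothings of $\R^4$ which are not diffeomorphic to an open subset of any compact smooth $4$--manifold. In particular the universal $\R^4$ of Freedman and Taylor has no such embedding, a fact previously known for spin and for definite ambient manifolds. Every open $4$--manifold has a smoothing with the same property at each of its ends.

The obstruction is a finiteness criterion: a compact $4$--manifold contains only a bounded number of disjoint copies of a certain exotic ball. The bound is sharp in the simply connected case. It also gives, for every closed oriented $4$--manifold, a topologically slice link which is not smoothly slice in that manifold.
\end{abstract}

\maketitle

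\section*{Introduction}

A basic question about exotic $\R^4$'s, which goes back to the universal smoothing of M. Freedman and L. Taylor \cite{FT}, is whether each of them is diffeomorphic to an open subset of some compact smooth $4$--manifold. Topology gives no obstruction, since $\R^4$ lies in $S^4$, and the first exotic $\R^4$'s were in fact found inside closed manifolds. Still, one expects a compact manifold to have room for only a finite amount of exoticness.

C. Meni\~no Cot\'on and P. Schweitzer \cite{MS2} turn an expectation of this kind into a method for another realization problem, that of leaves of codimension one foliations. They place infinitely many exotic pieces along a discrete subset of an open manifold, and prove that a compact ambient space can account for only finitely many of them. One step of their argument, based on \cite{Taylor}, counts disjoint exotic shells in a closed spin manifold by cutting along all of them and changing what they bound. Here we follow the same plan in codimension zero, for arbitrary compact ambient manifolds. What makes this possible is the choice of the piece: an exotic ball which can be exchanged for a negative definite manifold containing a {\em smooth\/} Poincar\'e sphere.

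\medskip

\noindent{\bf Historical background.} The first exotic $\R^4$'s came from the work of A. Casson \cite{Casson}, Freedman \cite{Freedman} and S. Donaldson \cite{Don83}. R. Gompf used end--sums to obtain one which embeds in no closed definite manifold \cite{Gompf83}, and then an infinite family \cite{Gompf85}. C. Taubes \cite{Taubes87} found a continuum of them. Freedman and Taylor \cite{FT} built a smoothing $\mathbf U$ of $\R^4$ in which all the others embed, so the question above asks whether $\mathbf U$ embeds in a compact manifold. M. Furuta's inequality \cite{Furuta01}, as applied by \v Z. Bi\v zaca and J. Etnyre \cite{BE} and by Taylor \cite{Taylor}, excludes the compact spin manifolds.

Those arguments replace exotic balls by definite manifolds and reach an impossible intersection form. They give nothing when the ambient form is odd and indefinite, because the new form is then that of a connected sum of copies of $\CP$ and $\CPb$. Later tools, such as the genus function \cite{Gompf17}, embeddings in Stein surfaces \cite{Bennett} and end Floer homology \cite{EHL}, distinguish many more smoothings of open manifolds. As far as we know, however, no exotic $\R^4$ had been shown not to embed in $\CP\#\CPb$.

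Our main result answers the question.

\begin{thmA}\label{t:main}
There is a continuum of pairwise non--diffeomorphic smoothings of $\R^4$, none of which embeds smoothly in a compact smooth $4$--manifold. In particular $\mathbf U$ has no such embedding. Moreover, every connected open topological $4$--manifold has a smoothing in which no neighborhood of any end has such an embedding.
\end{thmA}

The compact manifold may be nonorientable, may have boundary, and may have any fundamental group. The theorem follows from a criterion, Theorem~\ref{t:criterion}, which has two further consequences. The first is an exact embedding number.

\begin{thmA}\label{t:sharp}
There is an oriented exotic $\R^4$, denoted $\RR$, such that for every $k\ge1$ the $k$--fold end--sum $\natural^k\RR$ embeds in $\#^k\CP$, but in no closed simply connected oriented $4$--manifold with $b^+<k$. Here embeddings are smooth and preserve orientation.
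\end{thmA}

\begin{thmA}\label{t:links}
For every closed connected oriented smooth $4$--manifold $Y$ there is a link in $S^3$ which bounds disjoint locally flat disks in $B^4$, but does not bound disjoint smooth disks in $Y\setminus\mathring B^4$, whatever their homology classes.
\end{thmA}

The criterion rests on an inequality: a simply connected $4$--manifold bounded by $k$ suitably oriented Poincar\'e spheres has $b^+\ge k$ (Theorem~\ref{t:bound}). We do not claim this inequality as new. It is a special case of a result announced by A. Daemi and M. Miller Eismeier \cite{DME}, which uses instanton homology modulo $2$ (compare \cite{Froyshov}) and from which we learned that such a bound should hold. So as not to depend on that work, we give a direct proof which needs no Floer homology. It combines the orbifold method of R. Fintushel and R. Stern \cite{FS85} and Furuta \cite{Furuta90} with a count of ends at an obstructed trivial connection, in the manner of \cite{Taubes84,Don86}.

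Sections 1, 2 and 3 establish the criterion and use only gauge theory. Section 4 constructs the exotic ball. Section 5 proves Theorems~\ref{t:main} and \ref{t:links}. Section 6 treats the embeddings that do exist and proves Theorem~\ref{t:sharp}.

\section{Instantons on icosahedral orbifolds}\label{s:orbifold}

We identify $\mathrm{SU}(2)$ with the group $\Sp(1)$ of unit quaternions, and its Lie algebra with $\im\HH$. Let $\Gamma\subset\Sp(1)$ be the binary icosahedral group, of order $120$, acting on $\HH$ by right multiplication. Orient $\HH$ by $1,\mathbf i,\mathbf j,\mathbf k$, and orient the Poincar\'e sphere $\Sigma=S^3/\Gamma$ as the boundary of $B^4/\Gamma$. A bar over a manifold reverses its orientation. Then $\Sigma$ bounds the negative definite $E_8$ plumbing, and $\overline\Sigma$ is $+1$ surgery on the right-handed trefoil \cite{GS}.

\begin{notation}\label{n:orbifold}
Let $W$ be a compact, simply connected, oriented smooth $4$--manifold whose boundary consists of $k$ copies of $\overline\Sigma$. Put $b=b^+(W)$ and suppose that
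\[
k=b+1 .
\]
We shall see in Section~\ref{s:criterion} that this is impossible. Attach a cone $B_j=\{|x|\le4\}/\Gamma$ to each boundary component. The result is a closed orbifold $X$ with singular points $p_1,\dots,p_k$. We use metrics which are standard on the $B_j$, and there we write $r=|x|$.
\end{notation}

An orbifold $\mathrm{SU}(2)$--bundle on $X$ has an isotropy representation $\tau_j:\Gamma\to\mathrm{SU}(2)$ at each $p_j$. Up to conjugacy, $\tau_j$ is the trivial representation $\theta$, the inclusion $\alpha$, or the Galois conjugate $\beta$ of $\alpha$. We need the Chern--Simons invariants of these representations \cite{FS90} and the numbers
\[
e(\tau)=\frac1{60}\sum_{\gamma\ne1}\frac{4-(\tr\tau(\gamma))^2}{2-\tr\alpha(\gamma)} .
\]
Their values are as follows.
\[
\begin{array}{c|ccc}
\tau&\theta&\alpha&\beta\\ \hline
\cs(\tau)\bmod 1&0&1/120&49/120\\
e(\tau)&0&59/15&71/15
\end{array}
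\]
The {\em charge\/} of a connection $A$ is $\kappa(A)=(8\pi^2)^{-1}\int_X\tr F_A^2$. An {\em instanton\/} is a connection with $F_A^+=0$. The next statement collects the standard foundations; see \cite{FU} and \cite[Chapter 4]{DK}, and \cite{Kawasaki,FS85,Lawson} for orbifolds.

\begin{theorem}\label{t:foundations}
\begin{enumerate}
\item The index of $d_A^*\oplus d_A^+$ is
\[
\ind A=8\kappa(A)-3(1+b)+\sum_j e(\tau_j).
\]
\item A sequence of instantons on a fixed bundle has a subsequence which converges, up to gauge and smoothly away from a finite set $Z$, to an instanton on some orbifold bundle. A positive amount of charge is lost at each point of $Z$. At a smooth point this amount is an integer. At $p_j$ it is congruent to $\cs(\tau_j)-\cs(\tau_j')$ modulo $1$, where $\tau_j'$ is the isotropy of the limit.
\item For a metric which is generic outside the $B_j$, the operator $d_A^+$ is onto for every irreducible instanton $A$, so that the moduli space is a manifold of dimension $\ind A$ near $A$. Moreover, every reducible instanton of charge at most $k/120$ is trivial.
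\end{enumerate}
\end{theorem}

In (3), unique continuation allows the variations of the metric to be confined to $W$, and there is no nontrivial flat connection because $W$ is simply connected. If $b>0$, a generic metric has no nonflat reducible instanton. If $b=0$, then $k/120<1$, whereas a reducible connection has trivial isotropy, since $\Gamma$ is perfect, and hence integral charge.

Fix such a metric. Let $\MM$ be the moduli space of instantons with charge $k/120$ and isotropy $\alpha$ at every $p_j$. These are irreducible because $\alpha$ is, and
\[
\dim\MM=4k-3(1+b)=b+1 .
\]
We shall cut $\MM$ down to dimension one by $b$ conditions on holonomy.

\begin{notation}\label{n:holonomy}
In $B_j$ take the ray from $p_j$ to $\partial B_j$ given by the positive real axis, and call its endpoint $y_j$. Choose an interior point $x_0$ of $W$ and a piecewise smooth embedded arc in $W$ which passes through $x_0,y_1,\dots,y_k$ in this order. The union of the arc and the rays is a tree.

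A {\em framing\/} of a connection consists of a frame at $x_0$ and, at each $p_j$ with isotropy $\alpha$, an identification of the isotropy representation with $\alpha$. By Schur's lemma the latter is unique up to sign. For such a point let $\varphi_j(A)\in\Sp(1)$ be the parallel transport from $p_j$ to $x_0$ along the tree.
\end{notation}

Given $u_1,\dots,u_b\in\Sp(1)$, consider the conditions
\begin{equation}\label{e:cuts}
\re\big(\varphi_{j+1}(A)^{-1}\varphi_j(A)\,u_j\big)=0,\qquad j=1,\dots,b .
\end{equation}
The $j$th condition makes sense whenever $\tau_j=\tau_{j+1}=\alpha$, and it does not depend on the framing. It involves only the restriction of $A$ to the path from $p_j$ to $p_{j+1}$ in the tree. {\em No point of $X$ lies on more than two of these paths.}

\begin{lemma}\label{l:cuts}
For generic $u_1,\dots,u_b$ the following hold.
\begin{enumerate}
\item The conditions \eqref{e:cuts} cut out transversely a $1$--manifold $\NN\subset\MM$ without boundary.
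\item If $s\ge1$, no irreducible instanton of index at most $b+1-4s$ satisfies $b-2s$ or more of the conditions.
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition asks a smooth map into $\Sp(1)/\pm1$ to take its value in a translate of a fixed projective plane. By Sard's theorem, for generic translates every subfamily of the conditions is transverse on each of the countably many moduli spaces of irreducible instantons on which it is defined. This gives (1). The set in (2) has dimension at most $1-2s<0$.
\end{proof}

\begin{definition}
A sequence in $\MM$ {\em collapses\/} if it converges to the trivial connection away from $p_1,\dots,p_k$ and loses charge $1/120$ at each of these points.
\end{definition}

\begin{proposition}\label{p:compact}
Every sequence in $\NN$ has a subsequence which either converges in $\NN$ or collapses.
\end{proposition}

\begin{proof}
Take a limit $A$ as in Theorem~\ref{t:foundations}(2), and suppose that $Z$ has $s\ge1$ points. A smooth point of $Z$ lowers the index by at least $8$. If $p_j\in Z$, the charge lost there is at least $1/120$, $1$ or $72/120$, according as the new isotropy is $\theta$, $\alpha$ or $\beta$. The index is then lowered by at least
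\[
\tfrac8{120}+\tfrac{59}{15}=4,\qquad 8,\qquad\text{or}\qquad \tfrac{8\cdot72}{120}+\tfrac{59}{15}-\tfrac{71}{15}=4 .
\]
Hence $\ind A\le b+1-4s$. At least $b-2s$ of the paths miss $Z$, and the corresponding conditions pass to the limit. By Lemma~\ref{l:cuts} the instanton $A$ is reducible, and therefore trivial. So each $p_j$ loses at least $1/120$, and this accounts for the whole charge.
\end{proof}

\section{A criterion for non--embedding}\label{s:criterion}

\begin{definition}\label{d:ball}
Let $K$ be a topological $4$--ball with bicollared boundary in the interior of an oriented smooth $4$--manifold. We call $K$ {\em icosahedral\/} if there are an oriented smooth $4$--manifold $V$ with $\partial V=\overline\Sigma$ and a compact topological submanifold $N\subset V$ such that:
\begin{itemize}
\item $N$ is simply connected, $b^+(N)=0$, and $\partial N$ is the union of $\partial V$ and a bicollared $3$--sphere;
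\item there is an orientation preserving diffeomorphism from a neighborhood of $\partial K$ onto a neighborhood of that sphere, under which the points of $K$ correspond to the points of $N$.
\end{itemize}
In an unoriented manifold, a ball is icosahedral if it is so for one of the two orientations of a neighborhood.
\end{definition}

\begin{theorem}\label{t:criterion}
A closed, simply connected, oriented smooth $4$--manifold $Y$ contains at most $b^+(Y)$ disjoint icosahedral balls. For an arbitrary compact smooth $4$--manifold $Y$, the number of disjoint icosahedral balls of either orientation is bounded by a constant $c(Y)$.

Consequently, a smooth $4$--manifold which contains infinitely many disjoint icosahedral balls embeds in no compact smooth $4$--manifold.
\end{theorem}

We deduce it from the inequality mentioned in the introduction.

\begin{theorem}[compare \cite{DME}]\label{t:bound}
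If $W$ is a compact, simply connected, oriented smooth $4$--manifold whose boundary consists of $k$ copies of $\overline\Sigma$, then $b^+(W)\ge k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Suppose first that $Y$ is closed, oriented and simply connected, and that it contains $k$ disjoint icosahedral balls. Replace each ball by its manifold $N$. The gluing maps are diffeomorphisms of open sets, so the result $W$ is smooth. Its boundary consists of $k$ copies of $\overline\Sigma$. Since the cuts are made along bicollared $3$--spheres, $W$ is simply connected and its intersection form is the sum of those of $Y$ and of the inserted pieces. Hence $k\le b^+(W)=b^+(Y)$.

In the general case, by doubling along the boundary, treating components separately and lifting the balls to the orientation cover, we may take $Y$ closed, connected and orientable. Let $\pi_1(Y)$ be generated by $g$ elements. Given $k$ disjoint icosahedral balls, orient $Y$ so that at least half of them are icosahedral for that orientation. Removing the balls does not change $\pi_1$, so the generators are represented by disjoint smooth circles which miss them. Surgery on these circles gives a simply connected manifold $Y'$ which contains the balls, with $b_2(Y')\le b_2(Y)+2g$. Thus $k\le 2b_2(Y)+4g$.
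\end{proof}

For Theorem~\ref{t:bound} we return to Notation~\ref{n:orbifold} and describe the collapsing sequences. The standard instanton of scale $\lambda$ on $\HH$ and its curvature are
\begin{equation}\label{e:standard}
\frac{\im(\bar x\,dx)}{\lambda^2+r^2}\qquad\text{and}\qquad\frac{\lambda^2\,d\bar x\wedge dx}{(\lambda^2+r^2)^2}.
\end{equation}
It descends to $\HH/\Gamma$ with isotropy $\alpha$ and charge $1/120$. Let $A$ be a framed connection with $\tau_j=\alpha$ and $F_A(p_j)\ne0$. Let $\lambda_j(A)$ be the scale for which the curvature in \eqref{e:standard} has norm $|F_A(p_j)|$ at the origin, and put
\[
\Pi_j(A)=\lambda_j(A)\,\varphi_j(A)\in\HH .
\]

The group $G=\Sp(1)\times\{\pm1\}^k$ acts on framings. The space $\widetilde\MM$ of framed elements of $\MM$ is a principal $G/\pm1$ bundle over $\MM$, of dimension $b+4$. The map $\Pi=(\Pi_1,\dots,\Pi_k)$ is equivariant for the action $(g,\varepsilon)\cdot q=(\varepsilon_jgq_j)_j$ on $\HH^k$. We let $G$ act on $(\im\HH)^b$ through conjugation by $g$. The {\em support\/} of $q\in\HH^k$ is $\{j\mid q_j\ne0\}$, and $q$ is {\em full\/} if no $q_j$ vanishes.

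\begin{lemma}\label{l:gluing}
There are $\epsilon>0$ and a continuous $G$--equivariant map
\[
\Psi:\{q\in\HH^k\mid |q|<\epsilon\}\longrightarrow(\im\HH)^b
\]
with the following properties.
\begin{enumerate}
\item On the set of full points, $\Psi$ is smooth and has $0$ as a regular value. There is an equivariant diffeomorphism $q\mapsto A(q)$ from the set of full zeros of $\Psi$ onto an open subset of $\widetilde\MM$, and $\Pi(A(q))=q$.
\item Every collapsing sequence, framed in any way, is eventually of the form $A(q^n)$ with $q^n\to0$.
\item If $q$ is a zero of $\Psi$ with support $I$, there is a framed instanton of charge $|I|/120$, with isotropy $\alpha$ at $p_j$ for $j\in I$ and $\theta$ at the other points, such that $\Pi_j=q_j$ for $j\in I$.
\end{enumerate}
\end{lemma}

This is proved in Section~\ref{s:end}. No formula for $\Psi$ is needed, thanks to the next lemma. Put $U=(\im\HH)^b\times\R^b$, where $G$ acts on the $j$th real coordinate by the sign $\varepsilon_j\varepsilon_{j+1}$.

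\begin{lemma}\label{l:count}
Let $S$ be a sphere about the origin of $\HH^{b+1}$ and let $f:S\to U$ be continuous and $G$--equivariant. Suppose that all zeros of $f$ are full, and that near them $f$ is smooth and submersive. Then the number of $G$--orbits of zeros is odd.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:bound}]
Suppose that $k>b=b^+(W)$. Filling boundary components with negative definite $E_8$ plumbings changes neither $\pi_1$ nor $b^+$, so we may assume that $k=b+1$. Define an equivariant map into $U$ by
\[
f(q)=\Big(\Psi(q),\ \big(\re(\bar q_{j+1}q_ju_j)\big)_{j=1}^b\Big).
\]
Let $q\ne0$ be a zero of $f$ with $s$ vanishing coordinates. Lemma~\ref{l:gluing}(3) gives an irreducible instanton of index $b+1-4s$ which satisfies at least $b-2s$ of the conditions \eqref{e:cuts}. So $s=0$ by Lemma~\ref{l:cuts}.

It follows that $(f^{-1}(0)\setminus\{0\})/G$ is identified with an open subset of $\NN$, on which $|q|$ is a smooth proper function with values in $(0,\epsilon)$. Let $\delta$ be a regular value of this function. A sequence with $|q|\to0$ has unbounded curvature, so it has no limit in $\NN$. Therefore $\NN\setminus\{|q|<\delta\}$ is a $1$--manifold whose boundary is the level $|q|=\delta$. It is compact by Proposition~\ref{p:compact} and Lemma~\ref{l:gluing}(2). So this level has an even number of points.

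On the other hand, the restriction of $f$ to the sphere of radius $\delta$ is submersive at its zeros, by Lemma~\ref{l:gluing}(1), Lemma~\ref{l:cuts}(1) and the choice of $\delta$. By Lemma~\ref{l:count} the same number is odd, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:count}]
Consider first the map
\[
f_0(q)=\Big(\big(q_j\mathbf i\bar q_j-q_{j+1}\mathbf i\bar q_{j+1}\big)_j,\ \big(\re(\bar q_{j+1}q_j)\big)_j\Big).
\]
The first group of components vanishes exactly when $q_{j+1}=q_je^{\mathbf it_j}$ for some angles $t_j$. Such points are full, and these equations are transverse because $x\mapsto x\mathbf i\bar x$ is a submersion on $\HH\setminus\{0\}$. The second group then says that $\cos t_j=0$. So $f_0$ satisfies the hypotheses, and its zeros $q_{j+1}=\pm q_j\mathbf i$ form a single orbit.

After an equivariant approximation away from its zeros, $f$ is smooth. For parameters $v_{ij}\in\im\HH$ and $v_j'\in\HH$ define an equivariant homotopy
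\[
f_t(q)=(1-t)f_0(q)+tf(q)+t(1-t)\Big(\big(\textstyle\sum_iq_iv_{ij}\bar q_i\big)_j,\ \big(\re(\bar q_{j+1}q_jv_j')\big)_j\Big).
\]
Let $S_I\subset S$ be the set of points with support $I$, and put $s=b+1-|I|$. By equivariance, $f_t$ maps $S_I$ into the subspace $U_I$ on which the $j$th real coordinate vanishes unless $j,j+1\in I$. We have $\dim U_I\ge4b-2s$. At each point of $S_I\times(0,1)$ the last term is a linear function of the parameters with image $U_I$. So, for generic parameters, $0$ is a regular value of every map $S_I\times(0,1)\to U_I$.

The zero set of this map has dimension at most
\[
4(b+1-s)-(4b-2s)=4-2s .
\]
It is a union of $3$--dimensional orbits, so it is empty for $s\ge1$. Thus all zeros of the homotopy are full. The group $G/\pm1$ acts freely on them, and the quotient is a compact $1$--manifold whose boundary consists of the orbits of zeros of $f_0$ and of $f$.
\end{proof}

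\section{The end of the moduli space}\label{s:end}

In this section we prove Lemma~\ref{l:gluing}. The construction is the usual one for gluing concentrated instantons to an obstructed connection \cite{Taubes84,Don86,DK}. We give the proof because we need continuity of $\Psi$ where only some of the scales vanish. Constants $C$ are independent of $q$.

\begin{notation}\label{n:norms}
Let $q\in\HH^k$ be small, with support $I$. Put $\lambda_j=|q_j|$, $\hat x=x/|x|$ and $X_q=X\setminus\{p_j\mid j\notin I\}$. Fix a cutoff $\chi(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. On the trivial bundle over $X\setminus\{p_1,\dots,p_k\}$ let $A_q$ be the connection form which vanishes on $W$ and equals
\[
-\chi(r)\,\frac{q_j\,(d\hat x\,\hat x^{-1})\,\bar q_j}{\lambda_j^2+r^2}
\]
on $B_j$. For $j\in I$, the change of gauge $(q_j/\lambda_j)\hat x$ turns $A_q$ into \eqref{e:standard} on $r\le1$. We call this the {\em regular gauge}, and we use it to extend the bundle over $p_j$ and to frame it there. Then $\Pi_j(A_q)=q_j$. The form $F^+(A_q)$ is supported in the shells $1\le r\le2$, where it is $O(|q|^2)$ with all its derivatives. We write $d_q$ for $d_{A_q}$.

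Define positive weights on $X_q$, constant on $W$ and given for $r\le3$ in $B_j$ by
\[
\rho=(\lambda_j^2+r^2)^{1/2},\qquad w=\rho^{1/2}+(\lambda_j/\rho)^{1/2}.
\]
About each $z\in X_q$ take the ball whose radius is a small fixed multiple of $\rho(z)$, lifted to $\HH$ if necessary, and dilate it by $1/\rho(z)$. Use the regular gauge if $r(z)\le\lambda_j$, and the original trivialization otherwise. In these charts $A_q$ and its derivatives are uniformly bounded. For a form $a$ with values in the adjoint bundle, let $\|a\|_m$ be the supremum over $z$ of $w(z)^{-1}$ times the H\"older $C^{m,1/2}$ norm of $a$ in the chart at $z$.
\end{notation}

A $1$--form satisfies $|a|\le C\|a\|_1\,w/\rho$. The weight $w$ is uniformly bounded, and
\begin{equation}\label{e:integral}
\int_0^3\frac w\rho\,dr\le C,\qquad\int_{R\lambda_j}^{1/R}\frac w\rho\,dr\le CR^{-1/2}\quad(R\ge1).
\end{equation}

Choose a function $\sigma_0$ of integral one, and self-dual forms $\sigma_1,\dots,\sigma_b$ which pair nondegenerately with the harmonic self-dual forms of $X$. By unique continuation all of them can be supported in the interior of $W$. Our unknown is a triple $y=(a,\psi,\eta)$, where $a$ is a $1$--form on $X_q$, $\psi\in(\im\HH)^b$ and $\eta\in\im\HH$. Put $\|y\|=\|a\|_1+|\psi|+|\eta|$ and
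\[
\FF_q(y)=\Big(\rho^2(d_q^*a-\eta\sigma_0),\ \ F^+(A_q+a)-\sum_{j=1}^b\psi_j\sigma_j,\ \ \big(q_j^{-1}\Pi_j(A_q+a)-1\big)_{j\in I}\Big).
\]
We measure the first two components with $\|\cdot\|_0$ and the third with the norm of $\HH^I$. Then $\|\FF_q(0)\|\le C|q|^2$.

On a ball of fixed radius about $0$, the map $\FF_q$ is smooth and its first two derivatives are bounded independently of $q$. For the first two components this holds because $w$ is bounded. For the third, $\lambda_j^2F_{A_q+a}(p_j)$ is a fixed polynomial in the rescaled $1$--jet of $a$, and parallel transport is controlled by \eqref{e:integral}. Let $L_q$ be the derivative of $\FF_q$ at $0$.

\begin{lemma}\label{l:linear}
For all sufficiently small $q$, and all $y$ of finite norm, $\|y\|\le C\|L_qy\|$.
\end{lemma}

\begin{lemma}\label{l:close}
Let $A_n$ be a framed collapsing sequence. Then $q^n=\Pi(A_n)$ is defined for large $n$ and tends to $0$. Moreover $A_n$ is isomorphic, as a framed connection, to $A_{q^n}+a_n$ with $\|a_n\|_1\to0$.
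\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:gluing}]
By Lemma~\ref{l:linear} and the bound on second derivatives, there is $c_0>0$ such that, for every small $q$, the equation $\FF_q(y)=0$ has at most one solution with $\|y\|\le c_0$. If $q$ is full, then $X_q=X$ and $L_q$ is Fredholm of index
\[
(b+1)+3b+3-4k=0 .
\]
So $L_q$ has a uniformly bounded inverse, and the contraction principle gives a solution $y(q)=(a(q),\Psi(q),\eta(q))$ with $\|y(q)\|\le C|q|^2$. The bundles for nearby full parameters can be identified smoothly, so $y(q)$ depends smoothly on $q$. By uniqueness $\Psi$ is equivariant.

Now let full parameters $q^n$ converge to an arbitrary small $q$. A subsequence of $y(q^n)$ converges in $C^1$ on compact subsets of $X_q$, and the limit $y$ has $\|y\|\le C|q|^2\le c_0$. For $j\in I$ the path from $p_j$ to $x_0$ is a compact subset of $X_q$. Hence all the equations pass to the limit, and $\FF_q(y)=0$. By uniqueness $y$ depends only on $q$. Thus $\Psi$ extends continuously to a ball $|q|<\epsilon$.

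Suppose that $\Psi(q)=0$. Then $A(q)=A_q+a(q)$ is an instanton on $X_q$. Near a point $p_j$ with $j\notin I$ we have $A_q=0$, and $a=a(q)$ satisfies
\[
d^*a=0,\qquad d^+a+(a\wedge a)^+=0,\qquad |a|\le Cr^{-1/2}.
\]
These equations hold weakly across $p_j$, and $a\in L^7$. By elliptic regularity $a$ is smooth at $p_j$. The bundle is that of $A_q$, so the charge is $|I|/120$. This proves (3).

At a full zero $q$, differentiating $A_q+a(q)$ along $v\in\ker d\Psi$ gives a solution of the linearized instanton equation, and hence a tangent vector to $\widetilde\MM$. Its image under $d\Pi$ is $v$. So $\dim\ker d\Psi\le b+4=4k-3b$, and $d\Psi$ is onto. Therefore $q\mapsto A(q)$ is a smooth map between manifolds of the same dimension with left inverse $\Pi$. This proves (1).

For (2) it remains to fix the gauge. Let $q$ be full and let $u$ be a section of the adjoint bundle with $u(x_0)=0$. By \eqref{e:integral}, $\sup|u|\le C\|d_qu\|_1$. We also have $u(p_j)=0$, since $\Gamma$ fixes no nonzero vector of $\im\HH$. So $e^u$ preserves the framing and leaves $\Pi$ unchanged, and therefore
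\[
L_q(d_qu,0,\eta)=\big(\rho^2(d_q^*d_qu-\eta\sigma_0),\ [F^+(A_q),u],\ 0\big).
\]
The middle term is $O(|q|^2\sup|u|)$. For small $q$, Lemma~\ref{l:linear} gives
\[
\|d_qu\|_1+|\eta|\le C\|\rho^2(d_q^*d_qu-\eta\sigma_0)\|_0 .
\]
On pairs with $u(x_0)=0$, the operator $(u,\eta)\mapsto d_q^*d_qu-\eta\sigma_0$ has index zero. So it has a uniformly bounded inverse.

The gauge transformation $e^u$ replaces $a$ by $a'=e^uae^{-u}-(d_qe^u)e^{-u}$. This expression has uniformly bounded first and second derivatives near $0$, for the norms $\|a\|_1$ and $\|d_qu\|_1$. By the implicit function theorem, if $\|a\|_1$ is smaller than a fixed constant we can choose $u$ and $\eta$ with
\[
d_q^*a'=\eta\sigma_0,\qquad \|a'\|_1+|\eta|\le C\|a\|_1 .
\]
Apply this to the forms $a_n$ of Lemma~\ref{l:close}. We obtain zeros $(a_n',0,\eta_n)$ of $\FF_{q^n}$ whose norms tend to $0$. By uniqueness, $\Psi(q^n)=0$ and $A_n=A(q^n)$ for large $n$.
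\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
Otherwise there are $q^n\to0$, with a fixed support $I$, and $y_n=(a_n,\psi_n,\eta_n)$ with $\|y_n\|=1$ and $\|L_{q^n}y_n\|\to0$. The Schauder estimates in the charts of Notation~\ref{n:norms} show that
\begin{equation}\label{e:lower}
\sup\frac{\rho|a_n|}{w}+|\psi_n|+|\eta_n|\ \text{ is bounded away from }0 .
\end{equation}
We examine three regions, passing to subsequences as needed.

{\em Away from the singular points.} The $y_n$ converge locally to $(a,\psi,\eta)$ with $d^*a=\eta\sigma_0$, $d^+a=\sum\psi_j\sigma_j$ and $|a|\le Cr^{-1/2}$. These equations hold weakly on all of $X$. Pairing with constants and with harmonic self-dual forms gives $\eta=0$ and $\psi=0$. Then $a$ is harmonic, and it vanishes because $b_1(X)=0$.

{\em At the scale of an instanton.} Let $j\in I$ and dilate $B_j$ by $1/\lambda_j$. In the regular gauge the $a_n$ converge locally to a $\Gamma$--invariant form $a$ on $\HH$ with
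\[
d_A^*a=0,\qquad d_A^+a=0,\qquad|a|\le C(1+r)^{-3/2},
\]
where $A$ is the standard instanton of scale one. Call its curvature $F$.

The space of solutions with this decay, invariant or not, has dimension $8$. Indeed, on flat space the complexification of $d_A^*\oplus d_A^+$ is the sum of two copies of the Dirac operator coupled to the adjoint bundle. By conformal invariance a solution gives harmonic spinors on $S^4$ minus a point, with a singularity of order at most $3/2$, which is removable. On $S^4$ this Dirac operator has index $4$ and no cokernel \cite{AHS}.

The contractions $\iota_vF$, with $v(x)=\xi x+\zeta$ and $\xi,\zeta\in\HH$, are solutions, because $v$ is conformal and the skew part of $\nabla v$ is self-dual. They form a space of dimension $8$, so $a$ is one of them. Invariance under $\Gamma$ forces $\zeta=0$.

We now use the third component of $L_{q^n}y_n$. Its real part shows that the derivative of $|F(0)|$ in the direction $a$ vanishes. That derivative is $2\re\xi\,|F(0)|$. Its imaginary part is, up to sign, the integral of $a_n$ from $p_j$ to $x_0$ in a parallel frame. By \eqref{e:integral} and the previous step, this integral converges to
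\[
\int_0^\infty a(\partial_r)\,dr=\int_0^\infty\frac{r(\bar\xi-\xi)}{(1+r^2)^2}\,dr=-\im\xi .
\]
Hence $\xi=0$ and $a=0$.

{\em In a neck.} By \eqref{e:lower} and the two previous steps, $\rho|a_n|/w$ is bounded below at points $z_n$ of some $B_j$ with $r(z_n)\to0$ and $\lambda_j/r(z_n)\to0$. Dilate by $1/r(z_n)$ and divide $a_n$ by $w(z_n)$. The connection forms tend to $0$, and we obtain a nonzero form $a$ on $\HH\setminus\{0\}$ with
\[
d^*a=0,\qquad d^+a=0,\qquad|a|\le C(r^{-1/2}+r^{-3/2}).
\]
Its coefficients are harmonic functions. They are $o(r^{-2})$ at the origin, so they extend over it, and they tend to $0$ at infinity. Thus $a=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:close}]
Lift $A_n|_{B_j}$ to the ball in $\HH$. There the charge tends to $1$ and concentrates at the origin. Rescaling at a maximum point $z_n$ of $|F_{A_n}|$ produces a nonflat instanton on $\HH$ of charge at most one. This is a standard instanton with some center and scale \cite{AHS}. The distance $|z_n|$ is bounded by a constant times the scale, for otherwise a second unit of charge would concentrate at $-z_n$. So we may rescale at the origin instead, and then $\Gamma$--invariance places the center at the origin.

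Hence $\lambda=\lambda_j(A_n)$ is defined and tends to $0$. Use the radial gauge given by the framing at $p_j$. After dilation by $1/\lambda$, the forms $A_n$ converge smoothly on compact sets to a constant conjugate of the standard form of scale one. By Schur's lemma the conjugating element is $\pm1$.

No charge is left for the neck. Identify the neck conformally with a cylinder, with coordinate $\log r$. We use the decay estimate \cite[Proposition 7.3.3]{DK}: an instanton of sufficiently small energy on $S^3\times(-T,T)$ satisfies $|F|\le Ce^{2(|t|-T)}$ for $|t|\le T-1$. With elliptic regularity, it shows that the curvature of $A_n$ and its covariant derivatives, measured in the cylindrical metric, are
\[
O(m(r))\quad\text{for }\lambda\le r\le3,\qquad\text{where }m(r)=r^2+\lambda^2/r^2 .
\]

Change the radial gauge by $\hat x$. Then $A_n$ becomes a path $b_n(r)$ of connection forms on $\Sigma$, and $r\partial_rb_n$ is a component of the curvature. Integrating, we get $b_n(r)-b_n(\sqrt\lambda)=O(m(r))$ in each $C^l$ norm. For fixed $R$ the forms $b_n(R\lambda)$ have a limit of size $O(R^{-2})$, so $b_n(\sqrt\lambda)\to0$. The curvature of $b_n(\sqrt\lambda)$ is $O(\lambda)$, and $H^1(\Sigma;\R)=0$. Passing to Coulomb gauge on $\Sigma$, we find $v_n:\Sigma\to\im\HH$, tending to $0$ and vanishing at the point $1$, such that $e^{v_n}$ makes $b_n(\sqrt\lambda)$ of size $O(\lambda)$.

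Apply $e^{v_n}$ on $r\ge\lambda$, cut off so as to be the identity on $r\le\lambda/2$. Then conjugate by the constant $\varphi_j(A_n)$. Since $m\ge2\lambda$, in this trivialization both $A_n$ and $A_{q^n}$ are $O(m(r))$ on the neck. Consider their difference for a fixed large $R$.
\begin{itemize}
\item On $r\le R\lambda$ it tends to $0$ after dilation.
\item On $1/R\le r\le3$ it tends to $0$. Indeed, for any $R'>R$, the form $A_n$ is $O(R'^{-2})+o(1)$ at $r=1/R'$, and its curvature tends to $0$ on $r\ge1/R'$.
\item On $R\lambda\le r\le1/R$ its weighted norm is at most $C\sup(m/w)\le CR^{-3/2}$.
\end{itemize}
So the weighted norm of the difference tends to $0$ on $r\le3$.

Outside the regions $r<2$ there is a trivialization, compatible with the frame at $x_0$, in which $A_n\to0$ smoothly. On each shell $2\le r\le3$ the derivatives of the transition function between the two trivializations tend to $0$. In the inner trivialization, transport from $p_j$ along the real ray equals $\varphi_j(A_n)$. In the outer one, transport from the shell to $x_0$ tends to $1$. The total transport is $\varphi_j(A_n)$ by definition, so the transition function tends to $1$. A cutoff now joins the trivializations and gives the required framed isomorphism.
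\end{proof}

The proofs of Theorems~\ref{t:bound} and \ref{t:criterion} are now complete.

\section{Exotic balls in $\R^4$}\label{s:exotic}

\subsection{Background}

We use the following facts; see also \cite[Chapters 6 and 9]{GS}.

\begin{theorem}[Casson \cite{Casson}, Freedman \cite{Freedman}]\label{t:casson}
Let $V$ be a simply connected oriented smooth $4$--manifold. Let $h,h'\in H_2(V)$ satisfy $h\cdot h=h\cdot h'=1$, with $h'\cdot h'$ even. Then $h$ is carried by an open subset $O\subset V$ which is the interior of a $4$--ball with a Casson handle attached along the $+1$--framed unknot. The manifold $O$ is homeomorphic to $\CP$ minus a point. The standard embedding of a Casson handle in a $2$--handle embeds $O$ smoothly in $\CP$, preserving orientation.
\end{theorem}

To form the {\em end--sum\/} $M\natural M'$ of two open smooth $4$--manifolds, one deletes an open tubular neighborhood of a proper ray from each of them and identifies the two new boundaries, respecting orientations when these are given \cite{Gompf85,CG}. Any prescribed compact subsets can be kept away from the rays. The end--sum embeds in the connected sum $M\#M'$ taken at points of the rays. If $M'$ is homeomorphic to $\R^4$, the operation replaces a half-space in $M$ by a homeomorphic half-space, so $M\natural M'$ is homeomorphic to $M$. The same is true of simultaneous end--sums along a locally finite family of disjoint rays in $M$.

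The next theorem is needed only for the cardinality statement in Theorem~\ref{t:main}.

\begin{theorem}[Taubes {\cite[Theorem 1.4]{Taubes87}}]\label{t:taubes}
Let $M$ be a simply connected, positive definite smooth $4$--manifold with one end. Suppose that the end is a chain of copies of one compact simply connected cobordism between bicollared topological $3$--spheres, all joined by the same diffeomorphism between neighborhoods of these spheres. Then $H_2(M)$ is an increasing union of diagonal unimodular lattices. In particular it does not contain the $E_8$ lattice.
\end{theorem}

\subsection{Icosahedral exotica}

We carry out the classical construction of an exotic $\R^4$ in $\CP$, as in \cite{Gompf85}, inside a manifold bounded by the Poincar\'e sphere.

\begin{notation}\label{n:R}
Let $V$ be the connected sum of $\CPb$ with the trace of $+1$ surgery on the right-handed trefoil. It is simply connected and $\partial V=\overline\Sigma$. The group $H_2(V)$ has an orthogonal basis $h,e$ with $h\cdot h=1$ and $e\cdot e=-1$. Theorem~\ref{t:casson}, with $h'=h+e$, gives a manifold $O$ which we regard as an open subset of both $V$ and $\CP$.

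Topologically $O$ is the plane bundle of Euler number one over a $2$--sphere $P$. For $t>0$ let $\nu_t\subset O$ be the closed disk bundle of radius $1/t$. Put
\[
\RR=\CP\setminus P,\qquad K_t=\CP\setminus\mathring\nu_t,\qquad N_t=V\setminus\mathring\nu_t .
\]
\end{notation}

\begin{proposition}\label{p:ball}
The manifold $\RR$ is homeomorphic to $\R^4$, and every $K_t$ is an icosahedral ball in $\RR$.
\end{proposition}

\begin{proof}
The boundary of $\nu_t$ is a bicollared $3$--sphere. By van Kampen's theorem $K_t$ and $N_t$ are simply connected. By the Mayer--Vietoris sequence $K_t$ is acyclic, and the intersection form of $N_t$ is $h^\perp=\langle-1\rangle$. So $K_t$ is a topological ball \cite{Freedman}, and $\RR$ is the union of this ball and an open collar. The set $O\setminus P$ is a neighborhood of $\partial\nu_t$ both in $\RR$ and in $V$. Its identity map is the diffeomorphism required in Definition~\ref{d:ball}.
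\end{proof}

\section{Non--embeddable exotica}\label{s:main}

\subsection{Smoothings of open manifolds}

Let $\RR_\infty$ be the end--sum of the standard $\R^4$ with infinitely many copies of $\RR$, along a locally finite family of rays. Let $\RR_t$ be the interior of $K_t$, and put
\[
\mathbf E_t=\RR_\infty\,\natural\,\overline{\RR}_t,\qquad t>0 .
\]

\begin{proof}[Proof of Theorem~\ref{t:main}]
Each $\mathbf E_t$ is homeomorphic to $\R^4$ and contains infinitely many disjoint icosahedral balls. By Theorem~\ref{t:criterion} it embeds in no compact smooth $4$--manifold. The same follows for $\mathbf U$, which contains it \cite{FT}.

We distinguish the $\mathbf E_t$ by an argument of Gompf \cite{Gompf93}. Suppose that $s<t$ and that there is an orientation preserving diffeomorphism $\mathbf E_t\to\mathbf E_s$. A compact neighborhood of $\overline K_s$ in $\overline\RR_t$ then embeds in $\mathbf E_s$, and it meets only finitely many of the summands. As $\RR\subset\CP$, we obtain an embedding $i$ of this neighborhood in $\overline\RR_s\#^n\CP$ for some $n$.

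Delete the interior of $i(\overline K_s)$ from $\overline K_s\#^n\CP$. What remains is a simply connected positive definite cobordism between two $3$--spheres, and $i$ identifies neighborhoods of these spheres. Fill the boundary component $\Sigma$ of $\overline N_s$ with the positive definite $E_8$ plumbing, and attach an infinite chain of copies of the cobordism to the other component. This contradicts Theorem~\ref{t:taubes}. So a diffeomorphism type occurs for at most two values of $t$, and there is a continuum of types.

Finally, let $M$ be any connected open topological $4$--manifold. It has a smoothing \cite{Quinn}. Choose an exhaustion by compact submanifolds. In each unbounded component of the complement of each of them choose a proper ray, all the rays being disjoint. This family is locally finite, and every neighborhood of an end contains infinitely many of its members. End--sum a copy of $\RR$ along each ray. The result is a new smoothing of $M$, in which every neighborhood of an end contains infinitely many disjoint icosahedral balls. Theorem~\ref{t:criterion} applies to each such neighborhood.
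\end{proof}

\subsection{Slice links}

The {\em trace\/} of a link is the $4$--ball with $0$--framed $2$--handles attached along its components.

\begin{lemma}\label{l:link}
There is a topologically slice link $L_0$ whose trace contains an icosahedral ball.
\end{lemma}

\begin{proof}
The manifold $O$ is exhausted by compact smooth submanifolds $O_n$, each consisting of a $4$--ball and a finite Casson tower. A standardly embedded tower is obtained from the $2$--handle by deleting tubular neighborhoods of disjoint disks, whose boundaries form an iterated ramified Whitehead double of the belt circle \cite{Casson,Freedman}. Hence $T=\CP\setminus\mathring O_n$ is the $4$--handle of $\CP$ with $2$--handles attached along a link $L_0$.

Take $n$ so large that $P\subset\mathring O_n$, and then $t$ so small that $O_n\subset\mathring\nu_t$. We get $K_t\subset\mathring T$ and $T\subset\RR$. Since $T$ embeds topologically in $S^4$, its intersection form vanishes, so all framings are zero. The closed complement of its $4$--ball in $S^4$ is a topological ball, and the cores of the $2$--handles are locally flat slice disks in that ball.
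\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:links}]
Let $L$ be the split union of $n$ copies of $L_0$, where $n>b_2(Y)+c(Y)$. It is topologically slice. Suppose that it bounds disjoint smooth disks in $Y\setminus\mathring B^4$. All linking numbers vanish, so the classes of these disks in $H_2(Y)$ are pairwise orthogonal. Therefore at most $b_2(Y)$ of them have nonzero square.

It follows that, for more than $c(Y)$ copies of $L_0$, all the disks induce the zero framing. The union of $B^4$ with neighborhoods of those disks is, up to orientation, a boundary sum of more than $c(Y)$ traces of $L_0$. By Lemma~\ref{l:link} this contradicts Theorem~\ref{t:criterion}.
\end{proof}

\section{Realization in compact manifolds}\label{s:realization}

Finite end--sums of $\RR$ do embed in closed manifolds, and the criterion gives the exact cost.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Since $\RR\subset\CP$, the end--sum $\natural^k\RR$ embeds in $\#^k\CP$. It contains $k$ disjoint balls which are icosahedral for its orientation. By Theorem~\ref{t:criterion}, every closed simply connected oriented manifold which contains it has $b^+\ge k$.
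\end{proof}

\begin{remark}
The exotic $\R^4$ of \cite[Example 5.10]{Taylor} is also the complement in $\CP$ of the core of a Casson handle. It is stated in passing in \cite[Section 1]{MS1} that its infinite end--sum embeds in $\CP$. This cannot hold for every choice of the handle. If that handle and the one in Notation~\ref{n:R} are replaced by a common refinement, then Theorem~\ref{t:sharp} applies, and already the sum of two copies fails to embed in $\CP$.
\end{remark}

\begin{remark}
The criterion also bears on the problem studied in \cite{MS1,MS2}. By Reeb stability, a nonproper leaf of a smooth foliation contains infinitely many disjoint copies of a neighborhood of any topological ball in it. Suppose that a smooth $4$--manifold contains an icosahedral ball and embeds in some compact $4$--manifold. Then it can occur only as a proper leaf, in any codimension. No hypothesis on its Taylor index is needed.
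\end{remark}

Our argument depends on the smooth Poincar\'e sphere in Definition~\ref{d:ball}. In Proposition~\ref{p:compact}, each point where charge is lost lowers the index by at least four and disturbs at most two of the conditions, and this has no evident analogue for a general exotic ball. We therefore leave the following open.

\begin{question}
Let $\mathbf E$ be an exotic $\R^4$ with a compact subset that does not embed smoothly in $S^4$. Can the infinite end--sum of copies of $\mathbf E$ embed in a compact smooth $4$--manifold?
\end{question}

\begin{thebibliography}{00}

\bibitem{AHS} Atiyah, M.F., Hitchin, N.J., and Singer, I.M. ``Self-duality in four-dimensional Riemannian geometry.'' \textit{Proc. Roy. Soc. London Ser. A} 362 (1978): 425--461.

\bibitem{Bennett} Bennett, J. ``Exotic smoothings via large $\R^4$'s in Stein surfaces.'' \textit{Algebr. Geom. Topol.} 16 (2016): 1637--1681.

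\bibitem{BE} Bi\v zaca, \v Z., and Etnyre, J. ``Smooth structures on collarable ends of $4$-manifolds.'' \textit{Topology} 37 (1998): 461--467.

\bibitem{CG} Calcut, J.S., and Gompf, R.E. ``On uniqueness of end sums and $1$-handles at infinity.'' \textit{Algebr. Geom. Topol.} 19 (2019): 1299--1339.

\bibitem{Casson} Casson, A.J. ``Three lectures on new-infinite constructions in $4$-dimensional manifolds.'' In \textit{\`A la recherche de la topologie perdue}, Progr. Math. 62, 201--244. Birkh\"auser, 1986.

\bibitem{DME} Daemi, A., and Miller Eismeier, M. ``Instantons, indefinite $4$-manifolds, and Dehn surgery.'' Announced work.

\bibitem{Don83} Donaldson, S.K. ``An application of gauge theory to four-dimensional topology.'' \textit{J. Diff. Geom.} 18 (1983): 279--315.

\bibitem{Don86} Donaldson, S.K. ``Connections, cohomology and the intersection forms of $4$-manifolds.'' \textit{J. Diff. Geom.} 24 (1986): 275--341.

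\bibitem{DK} Donaldson, S.K., and Kronheimer, P.B. \textit{The Geometry of Four-Manifolds}. Oxford University Press, 1990.

\bibitem{EHL} Eli, S., Hom, J., and Lidman, T. ``Distinguishing exotic $\R^4$'s with Heegaard Floer homology.'' Preprint (2026), arXiv:2601.08767.

\bibitem{FS85} Fintushel, R., and Stern, R.J. ``Pseudofree orbifolds.'' \textit{Ann. of Math.} 122 (1985): 335--364.

\bibitem{FS90} Fintushel, R., and Stern, R.J. ``Instanton homology of Seifert fibred homology three spheres.'' \textit{Proc. London Math. Soc.} 61 (1990): 109--137.

\bibitem{FU} Freed, D.S., and Uhlenbeck, K.K. \textit{Instantons and Four-Manifolds}. Springer, 1984.

\bibitem{Freedman} Freedman, M.H. ``The topology of four-dimensional manifolds.'' \textit{J. Diff. Geom.} 17 (1982): 357--453.

\bibitem{FT} Freedman, M.H., and Taylor, L.R. ``A universal smoothing of four-space.'' \textit{J. Diff. Geom.} 24 (1986): 69--78.

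\bibitem{Froyshov} Fr\o yshov, K.A. ``Mod 2 instanton homology and $4$-manifolds with boundary.'' Preprint (2023).

\bibitem{Furuta90} Furuta, M. ``Homology cobordism group of homology $3$-spheres.'' \textit{Invent. Math.} 100 (1990): 339--355.

\bibitem{Furuta01} Furuta, M. ``Monopole equation and the $\frac{11}{8}$-conjecture.'' \textit{Math. Res. Lett.} 8 (2001): 279--291.

\bibitem{Gompf83} Gompf, R.E. ``Three exotic $\R^4$'s and other anomalies.'' \textit{J. Diff. Geom.} 18 (1983): 317--328.

\bibitem{Gompf85} Gompf, R.E. ``An infinite set of exotic $\R^4$'s.'' \textit{J. Diff. Geom.} 21 (1985): 283--300.

\bibitem{Gompf93} Gompf, R.E. ``An exotic menagerie.'' \textit{J. Diff. Geom.} 37 (1993): 199--223.

\bibitem{Gompf17} Gompf, R.E. ``Minimal genera of open $4$-manifolds.'' \textit{Geom. Topol.} 21 (2017): 107--155.

\bibitem{GS} Gompf, R.E., and Stipsicz, A.I. \textit{$4$-Manifolds and Kirby Calculus}, Graduate Studies in Mathematics 20. American Mathematical Society, 1999.

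\bibitem{Kawasaki} Kawasaki, T. ``The index of elliptic operators over $V$-manifolds.'' \textit{Nagoya Math. J.} 84 (1981): 135--157.

\bibitem{Lawson} Lawson, T. ``Compactness results for orbifold instantons.'' \textit{Math. Z.} 200 (1988): 123--140.

\bibitem{MS1} Meni\~no Cot\'on, C., and Schweitzer, P.A. ``Exotic open $4$-manifolds which are nonleaves.'' \textit{Geom. Topol.} 22 (2018): 2791--2816. arXiv:1410.8182.

\bibitem{MS2} Meni\~no Cot\'on, C., and Schweitzer, P.A. ``Exotic non-leaves with infinitely many ends.'' arXiv:1808.08864.

\bibitem{Quinn} Quinn, F. ``Ends of maps. III: dimensions 4 and 5.'' \textit{J. Diff. Geom.} 17 (1982): 503--521.

\bibitem{Taubes84} Taubes, C.H. ``Self-dual connections on $4$-manifolds with indefinite intersection matrix.'' \textit{J. Diff. Geom.} 19 (1984): 517--560.

\bibitem{Taubes87} Taubes, C.H. ``Gauge theory on asymptotically periodic $4$-manifolds.'' \textit{J. Diff. Geom.} 25 (1987): 363--430.

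\bibitem{Taylor} Taylor, L.R. ``An invariant of smooth $4$-manifolds.'' \textit{Geom. Topol.} 1 (1997): 71--89.

\end{thebibliography}

\end{document}
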